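\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Hq{{\mathbb H}}
\def\F{{\mathbb F}}
\def\Ex{{\mathbb E}}
\def\a{\alpha}
\def\e{\varepsilon}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{pr}{Proposition}

\begin{document}

\title[The fifth Busemann-Petty problem]{The fifth Busemann-Petty problem for
bodies of revolution and complex convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fifth Busemann-Petty problem asks whether an origin symmetric convex body in
$\R^n$, $n\ge3$, must be an ellipsoid if the volume of a central hyperplane
section times the width in the perpendicular direction is constant. We give an
affirmative answer for bodies of revolution in every dimension, for a larger class
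of block-radial bodies, and for the unit balls of all two-dimensional complex and
quaternionic normed spaces. For bodies without symmetries we obtain it only under
an explicit curvature condition.
\end{abstract}
\maketitle

\section{Introduction}

The fifth of the ten problems published by Busemann and Petty in 1956 \cite{BP} is
the following. Let $K$ be an origin symmetric convex body in $\R^n$, $n\ge3$, with
support function $h_K$. Suppose that
\begin{equation}\label{bp5}
h_K(\xi)\,\vol_{n-1}(K\cap\xi^\perp)=\text{const},\qquad \xi\in S^{n-1}.
\end{equation}
Must $K$ be an ellipsoid? Geometrically, \eqref{bp5} says that the largest cone in
$K$ erected over a central section has the same volume for all sections.
Equivalently, the intersection body of $K$ is a dilate of the polar body of $K$.

In the plane the answer is negative, since every Radon curve \cite{Ra} satisfies
\eqref{bp5}. For $n\ge3$ the closest earlier result known to us is due to
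Alfonseca, Nazarov, Ryabogin and Yaskin \cite{ANRY}. They gave an affirmative
answer for bodies in a sufficiently small Banach-Mazur neighborhood of the
Euclidean ball.

In this article we obtain global results, which assume neither smoothness nor
closeness to the ball. They concern two classes of bodies.

To describe the first class, let $\R^n=V_0\oplus\dots\oplus V_m$ be an orthogonal
decomposition, and write $y=y^0+\dots+y^m$ with $y^j\in V_j$. We call $K$
{\it block-radial} if
\begin{equation}\label{block}
\|y\|_K=\nu(|y^0|,\dots,|y^m|)
\end{equation}
for some norm $\nu$ on $\R^{m+1}$ that is even in each variable. Bodies of
revolution are those with $m=1$ and $\dim V_0=1$. We prove in Theorem
\ref{thm-block} that the answer is affirmative if $m=1$. It is also affirmative
for every $m$ and every $\nu$ if $\dim V_j\ge3$ for $j=1,\dots,m$.

The second class consists of the complex convex bodies, the unit balls of norms on
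$\C^n$. Koldobsky, K\"onig and Zymonopoulou \cite{KKZ} solved the complex version
of the first Busemann-Petty problem for these bodies. We keep real hyperplanes, as
in \eqref{bp5}. In Theorem \ref{thm-complex} we show that the answer is
affirmative for every complex convex body in $\C^2=\R^4$ and every quaternionic
convex body in $\Hq^2=\R^8$.

Both proofs rest on a maximum principle. Equation \eqref{bp5} does not have an
obvious one: its linearization at the ball involves $n-1$ times an averaging
operator. For block-radial bodies we show that the ratio
$(\partial_k\nu/r_k):(\partial_0\nu/r_0)$, which is constant for ellipsoids, is an
average of its own values. The averaging kernel is minus the second derivative at
the origin of an even log-concave density, so it is non-negative. This use of
second derivatives and of Brunn's theorem comes from \cite{GKS} and \cite{KKZ}.
For complex bodies in $\C^2$, both polarity and the section operator preserve the
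order used in the method of moving spheres of Li and Zhu \cite{LZ}, \cite{Li}, and
we adapt that method.

We do not solve the problem in general. For bodies without symmetries we prove an
integral identity satisfied by every $2$-smooth solution. It gives an affirmative
answer whenever $\|x\|_K^{1-n}$ has positive Laplacian outside the origin (Theorem
\ref{thm-curv}).

For background see \cite{Bu}, \cite{Ga}, \cite{Sch}. Two related problems were
recently settled by other methods: the classification of fixed points of the
intersection body operator \cite{MSY}, and the lower-dimensional Busemann-Petty
problem \cite{LLX}.

\section{Elements of the integral approach to sections}

Throughout, $K$ is an origin symmetric convex body in $\R^n$ and
$\|\cdot\|=\|\cdot\|_K$. We write $|\cdot|$ and $(\cdot,\cdot)$ for the Euclidean
norm and scalar product. The letters $c,C$ denote positive constants, which may
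depend on $K$ and may change from line to line.

For $\xi\ne0$ put
$$a(\xi)=\frac1{|\xi|}\int_{\xi^\perp}e^{-\|y\|}\,dy
=\frac{(n-1)!}{|\xi|}\vol_{n-1}(K\cap\xi^\perp).$$
The image of the measure $e^{-\|y\|}dy$ under the functional $y\mapsto(\xi,y)$ has
a continuous density, and $a(\xi)$ is its value at zero. Condition \eqref{bp5}
takes the form
\begin{equation}\label{eq}
a(\xi)h_K(\xi)=c_0,\qquad \xi\ne0,
\end{equation}
with a constant $c_0>0$. A change of variables shows that
\begin{equation}\label{linear}
a(T^*\xi)=\frac1{|\xi|}\int_{\xi^\perp}e^{-\|T^{-1}y\|}\,dy
\qquad\text{if }\det T=1.
\end{equation}
The divergence theorem in the two half-spaces bounded by $\xi^\perp$ gives
\begin{equation}\label{half}
\int_{\R^n}\sgn(\xi,y)\,\nabla\|y\|\,e^{-\|y\|}\,dy=2a(\xi)\,\xi.
\end{equation}

We use the following standard facts about a convex function $f$; see
\cite[Ch. 1]{Sch}. It is differentiable almost everywhere, and at every point
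where all its partial derivatives exist. If $y$ is a subgradient of $f$ at
$\sigma$, then
\begin{equation}\label{onesided}
\partial_j^-f(\sigma)\le y_j\le\partial_j^+f(\sigma),
\end{equation}
where $\partial_j^\pm$ are the one-sided partial derivatives. If $\nu$ is a norm
with dual norm $\nu^*$, $\nu(y)=1$ and $\sigma=\nabla\nu(y)$, then
$\nu^*(\sigma)=1$ and $y$ is a subgradient of $\nu^*$ at $\sigma$.

The functional form of Brunn's theorem that we need is the following.

\begin{pr}[\cite{Pr}]\label{brunn}
A convolution of even log-concave probability densities on $\R$ is even and
log-concave. In particular, it attains its maximum at zero.
\end{pr}

In Section \ref{nosym} we also use the characterization of ellipsoids by the
symmetry of orthogonality.

\begin{pr}[\cite{Bl}, \cite{Ja}]\label{blaschke}
Let $n\ge3$, and let the norm of $K$ be differentiable outside the origin. Suppose
that for non-zero $x,y$ the equality $(\nabla\|x\|,y)=0$ implies
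$(\nabla\|y\|,x)=0$. Then $K$ is an ellipsoid.
\end{pr}

\section{Connection with Brunn's theorem}\label{connection}

In this section and the next, $K$ has the form \eqref{block} and $p_j=\dim V_j$.
We assume that
\begin{equation}\label{dims}
m=1\ \text{ and }\ p_1\ge2,\qquad\text{or}\qquad p_1,\dots,p_m\ge3.
\end{equation}
Let $Q=(0,\infty)^{m+1}$, let $e_0,\dots,e_m$ be the standard basis of $\R^{m+1}$,
and put $r(y)=(|y^0|,\dots,|y^m|)$. Fix unit vectors $u_j\in V_j$. For
$s\in\R^{m+1}$ put $\xi_s=\sum s_ju_j$, so that $h_K(\xi_s)=\nu^*(s)$.

For a unit vector $s\in Q$, an index $k\in\{1,\dots,m\}$ and a Borel function $F$
on $Q$, define
$$J^k_s(F)=-\frac1{s_0s_k}\int_{\xi_s^\perp}F(r(y))\,(y,u_0)(y,u_k)\,dy,$$
whenever the integral converges absolutely.

We may ignore null sets in this definition. Indeed, for almost all
$y\in\xi_s^\perp$, all the $y^j$ are non-zero and $y^1$ is not parallel to $u_1$.
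At such points the vectors $y^0,\dots,y^m,\xi_s$ are linearly independent, so the
map $r:\xi_s^\perp\to Q$ is a submersion there. Hence the preimage of a null
subset of $Q$ is a null subset of $\xi_s^\perp$.

Although $(y,u_0)(y,u_k)$ may change sign on $\xi_s^\perp$, the functional $J_s^k$
is positive. Put $\eta=(2n)^{-1/2}$ and
$$\Omega^k_s=\Big\{r\in Q:\ \sum_{j\ne k}s_jr_j<\eta\, s_kr_k\Big\}.$$

\begin{lemma}\label{positive}
The functional $J_s^k$ is integration against a non-negative measure on $Q$. On
$\Omega_s^k$ this measure is bounded below by
$$c\,r_0^2\,r_k^{-1}\prod_{j}r_j^{p_j-1}\,dr,$$
where $c$ depends only on $n$.
\end{lemma}

\begin{proof}
Let $\omega_j$ be the $u_j$-coordinate of a uniform random point on the unit sphere
of $V_j$. Let $\tilde\omega_j$ be the same for the unit ball of $V_j$. We take all
these variables independent. By the divergence theorem in the ball,
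\begin{equation}\label{stein}
\Ex\,\omega_jG(\omega_j)=\frac1{p_j}\,\Ex\,G'(\tilde\omega_j)
\end{equation}
for smooth $G$. On $[-1,1]$, the density of $\tilde\omega_j$ is proportional to
$(1-t^2)^{(p_j-1)/2}$. If $p_j\ge3$, the density of $\omega_j$ is proportional to
$(1-t^2)^{(p_j-3)/2}$. All these densities are even and log-concave.

Let $F$ be continuous with compact support in $Q$, and let $g_\e$ be the centered
Gaussian density on $\R$ with variance $\e$. Then
$$J_s^k(F)=-\frac1{s_0s_k}\lim_{\e\to0}\int_{\R^n}F(r(y))(y,u_0)(y,u_k)\,
g_\e((\xi_s,y))\,dy.$$
Pass to polar coordinates in every $V_j$, put $b_j=s_jr_j$, and apply
\eqref{stein} for $j=0$ and $j=k$. We get
\begin{equation}\label{kernel}
J_s^k(F)=C\lim_{\e\to0}\int_QF(r)\,\big(-\Ex\,g_\e''(X)\big)\,r_0^2r_k^2
\prod_jr_j^{p_j-1}\,dr,
\end{equation}
where $C$ depends only on the dimensions and
$$X=b_0\tilde\omega_0+b_k\tilde\omega_k+\sum_{j\ne0,k}b_j\omega_j.$$
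By \eqref{dims}, every summand has an even log-concave density. Let $f$ be the
density of $X$. Then $\Ex g_\e''(X)=(f*g_\e)''(0)$, which is non-positive by
Proposition \ref{brunn}. This proves the first statement.

If $r\in\Omega_s^k$, then $X=b_k(\tilde\omega_k+U)$, where $U$ is independent of
$\tilde\omega_k$ and $|U|\le\eta$. The density $\varphi$ of $\tilde\omega_k$ is
smooth on $(-1,1)$. Since $2\le p_k\le n$,
$$-\varphi''(t)=C(p_k-1)(1-t^2)^{(p_k-5)/2}\big(1-(p_k-2)t^2\big)\ge c
\qquad\text{for }|t|\le\eta.$$
Therefore, uniformly on compact subsets of $\Omega_s^k$,
$$-\Ex g_\e''(X)\longrightarrow -b_k^{-3}\,\Ex\varphi''(U)\ge c\,r_k^{-3}.$$
The second statement follows from \eqref{kernel}.
\end{proof}

We need two more bounds that are uniform in $s$. Put
$$w(r)=\frac{e^{-\nu(r)}}{|r|},\qquad
\Gamma^k_\delta=\Big\{r\in Q:\ \sum_{j\ne k}r_j^2<\delta^2r_k^2\Big\}.$$

\begin{lemma}\label{bounds}
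For every $\delta\in(0,1]$ there are $c,C>0$ such that, for all unit vectors
$s\in Q$,
$$J_s^k(w)\le C,\qquad J_s^k\big(w\,{\bf 1}_{\Gamma_\delta^k}\big)\ge c.$$
\end{lemma}

\begin{proof}
We have $w(r)\le F(r):=e^{-c|r|}/|r|$. The orthogonal projections of $u_0$ and
$u_k$ to $\xi_s^\perp$ have scalar product $-s_0s_k$. By rotation invariance,
$$J_s^k(F)=\frac1{n-1}\int_{\R^{n-1}}|y|e^{-c|y|}\,dy.$$
The upper bound now follows from Lemma \ref{positive}.

For the lower bound, let $\Phi(r)=\exp(-\sum r_j^2/(2\tau_j^2))$ and
$S=\sum s_j^2\tau_j^2$, with parameters $\tau_j>0$. For the corresponding Gaussian
measure on $\R^n$, the covariance of $(y,u_0)$ and $(y,u_k)$ conditioned on
$(\xi_s,y)=0$ equals $-s_0s_k\tau_0^2\tau_k^2/S$. Hence
$$J_s^k(\Phi)=(2\pi)^{(n-1)/2}\,S^{-3/2}\prod_j\tau_j^{q_j},$$
where $q_j=p_j+2$ for $j=0,k$, and $q_j=p_j$ otherwise. Differentiating in
$\tau_j$ gives
$$J_s^k(r_j^2\Phi)=\tau_j^2\Big(q_j-\frac{3s_j^2\tau_j^2}{S}\Big)J_s^k(\Phi).$$
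Take $\tau_k^2=(n+1)/\delta^2$ and $\tau_j=1$ for $j\ne k$, and put
$$\Psi=\Big(\delta^2r_k^2-\sum_{j\ne k}r_j^2\Big)\Phi.$$
Since $q_k-3\ge1$, $\sum_{j\ne k}q_j\le n$ and $S\le\tau_k^2$, we get
$J_s^k(\Psi)\ge J_s^k(\Phi)\ge c$. On the other hand,
$\Psi\le Cw\,{\bf 1}_{\Gamma_\delta^k}$ on $Q$. Apply Lemma \ref{positive} once
more.
\end{proof}

Now we bring in the equation. The functions
$$\a_j(r)=\frac{\partial_j\nu(r)}{r_j},\qquad j=0,\dots,m,$$
are defined almost everywhere in $Q$. They are non-negative and homogeneous of
degree $-1$, and $\nabla\|y\|=\sum_j\a_j(r(y))\,y^j$.

\begin{lemma}\label{identities}
If $K$ satisfies \eqref{eq}, then $\nu^*$ is differentiable in $Q$. For a unit
vector $s\in Q$, $x=\nabla\nu^*(s)$ and $1\le k\le m$,
\begin{equation}\label{id}
\frac{c_0}{\nu^*(s)^2}\,\frac{x_k}{s_k}=J_s^k(\a_0e^{-\nu}),\qquad
\frac{c_0}{\nu^*(s)^2}\,\frac{x_0}{s_0}=J_s^k(\a_ke^{-\nu}).
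\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{linear} to the shear $Ty=y+t(y,u_k)u_0$, for which
$T^*\xi_s=\xi_s+ts_0u_k$. By \eqref{eq},
$$\frac{c_0}{\nu^*(s+ts_0e_k)}=\int_{\xi_s^\perp}
\exp\big(-\|y-t(y,u_k)u_0\|\big)\,dy.$$
The norm is Lipschitz, and it is differentiable at almost every point of
$\xi_s^\perp$ by the remark on null sets above. By dominated convergence, the
right-hand side is differentiable at $t=0$, with derivative
$$\int_{\xi_s^\perp}\a_0(r(y))\,(y,u_0)(y,u_k)\,e^{-\|y\|}\,dy
=-s_0s_kJ_s^k(\a_0e^{-\nu}).$$
So $\partial_k\nu^*(s)$ exists and satisfies the first identity. Interchanging $0$
and $k$ in the shear gives the existence of $\partial_0\nu^*(s)$ and the second
identity.
\end{proof}

\section{The solution for block-radial bodies}

We continue to assume \eqref{dims}, and suppose that $K$ satisfies \eqref{eq}. The
first step is to exclude some degenerate behavior.

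Euler's identity $\nu=\sum r_j\partial_j\nu$ and the boundedness of $\nabla\nu$
give $\delta_0,c_1\in(0,1)$ such that, for every $k$ and almost all
$r\in\Gamma^k_{\delta_0}$,
\begin{equation}\label{axis}
\a_k(r)\ge\frac{c}{|r|},\qquad \frac{\partial_k\nu(r)}{|\nabla\nu(r)|}\ge c_1.
\end{equation}

\begin{lemma}\label{apriori}
For $1\le k\le m$ and all $s\in Q$,
\begin{equation}\label{dualbounds}
\partial_0\nu^*(s)\ge c\,\frac{s_0}{|s|},\qquad
\partial_k\nu^*(s)\le C\,\frac{s_k}{|s|}.
\end{equation}
Moreover, almost everywhere in $Q$,
\begin{equation}\label{primalbounds}
\a_0(r)\le\frac C{|r|},\qquad \a_k(r)\ge\frac c{|r|}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{axis} and Lemmas \ref{positive} and \ref{bounds},
$J_s^k(\a_ke^{-\nu})\ge c$. The second identity in \eqref{id} gives the first
inequality in \eqref{dualbounds}. Integrate it in $s_0$ and use the continuity of
$\nu^*$. We find that it also holds for $\partial_0^-\nu^*$ at the points of the
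closure of $Q$ with $s_0>0$.

Let $\nu$ be differentiable at $y\in Q$, with $\nu(y)=1$, and put
$\sigma=\nabla\nu(y)$. Both $|y|$ and $|\sigma|$ lie between two positive
constants. By \eqref{onesided}, $y_0\ge c\sigma_0$, which means $\a_0(y)\le C$.

It follows that $J_s^k(\a_0e^{-\nu})\le CJ_s^k(w)\le C$. The first identity in
\eqref{id} gives the second inequality in \eqref{dualbounds}. As before, it
extends to $\partial_k^+\nu^*$ at the non-zero points of the closure of $Q$. So
$y_k\le C\sigma_k$, which means $\a_k(y)\ge c$.
\end{proof}

Fix $k\ge1$, and let $\lambda$ be the largest number such that
$\a_k\ge\lambda\a_0$ almost everywhere. It is positive by \eqref{primalbounds}, and
finite because $\nu$ depends on $r_0$. Put
$$D=\a_k-\lambda\a_0\ge0,\qquad I(s)=J_s^k(De^{-\nu})\ge0.$$
By \eqref{id}, for a unit vector $s\in Q$ and $x=\nabla\nu^*(s)$,
\begin{equation}\label{Is}
I(s)=\frac{c_0}{\nu^*(s)^2}\Big(\frac{x_0}{s_0}-\lambda\frac{x_k}{s_k}\Big).
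\end{equation}

\begin{lemma}\label{continuation}
If $D=0$ almost everywhere in some cone $\Gamma_\delta^k$, then $D=0$ almost
everywhere in $Q$.
\end{lemma}

\begin{proof}
The derivative of $\nu$ along the vector field $Z(r)=\lambda r_ke_0-r_0e_k$ equals
$-r_0r_kD$. Since $\nu$ is Lipschitz, it is constant on the integral curves of $Z$
in $\Gamma_\delta^k$. By continuity, the same holds in the faces of this cone that
lie in the coordinate hyperplanes $r_j=0$, $j\ne0,k$. The integral curves are arcs
of the ellipses $r_0^2+\lambda r_k^2=\text{const}$, the other coordinates being
fixed.

Consider the face of the unit ball of $\nu$ with outer normal $e_k$. By the proof
of Lemma \ref{apriori}, $\partial_j\nu^*(e_k)=0$ for $j\ne0,k$. So this face lies
in the plane spanned by $e_0$ and $e_k$. It is a segment centered at
$e_k/\nu(e_k)$. Near that point the unit circle of this plane is an arc of an
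ellipse, so the face is a single point. Consequently
$$x=\nabla\nu^*(s)\to e_k/\nu(e_k)\qquad\text{as }s\to e_k.$$

Let $s\in Q$ be a unit vector close to $e_k$. Then $x$ lies in the closure of
$\Gamma^k_{\delta/2}$, and $x_0>0$ by \eqref{dualbounds}. The integral curve of $Z$
through $x$ stays for a while in the unit sphere of $\nu$, in both directions. The
functional $s$ attains its maximum over this sphere at $x$. Hence $(s,Z(x))=0$,
that is, $\lambda s_0x_k=s_kx_0$. By \eqref{Is}, $I(s)=0$, and by Lemma
\ref{positive}, $D=0$ almost everywhere in $\Omega_s^k$. As $s$ runs through a
sequence tending to $e_k$, these sets cover $Q$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm-block}
Let $n\ge3$, and let $K$ be block-radial with respect to a decomposition
$\R^n=V_0\oplus\dots\oplus V_m$. Suppose that $m=1$, or that $\dim V_j\ge3$ for
$j=1,\dots,m$. If $K$ satisfies \eqref{bp5}, then $K$ is an ellipsoid.

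In particular, the fifth Busemann-Petty problem has an affirmative answer for
origin symmetric bodies of revolution in every dimension $n\ge3$.
\end{theorem}

\begin{proof}
If $m=1$, relabel the blocks so that $p_1\ge2$. Then \eqref{dims} holds. Fix
$k\ge1$. We claim that $D=0$ almost everywhere.

Let $\nu$ be differentiable at $y\in Q$, with $\nu(y)=1$ and $\a_0(y)>0$. By
\eqref{primalbounds}, the vector $\sigma=\nabla\nu(y)$ belongs to $Q$. Put
$s(y)=\sigma/|\sigma|$. Then $\nabla\nu^*(s(y))=y$, $\nu^*(s(y))=1/|\sigma|$ and
$\sigma_j=\a_j(y)y_j$. So \eqref{Is} becomes
$$I(s(y))=c_0|\sigma|^3\,\frac{D(y)}{\a_0(y)\a_k(y)}.$$
By \eqref{primalbounds} and homogeneity,
\begin{equation}\label{loop}
D(y)\ge c\,\a_0(y)\,I(s(y))\qquad
\text{for almost all }y\in Q\text{ with }\a_0(y)>0.
\end{equation}

Suppose that $D>0$ on a set of positive measure. Put $\delta=\eta c_1$. By Lemma
\ref{continuation}, $D>0$ on a subset of $\Gamma_\delta^k$ of positive measure. If
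$s\in Q$ is a unit vector with $s_k\ge c_1$, then
$\Gamma_\delta^k\subset\Omega_s^k$ by the Cauchy-Schwarz inequality. Therefore
Lemma \ref{positive} gives
$$I(s)\ge c\qquad\text{whenever }s_k\ge c_1.$$

By \eqref{axis} and \eqref{loop}, it follows that $D\ge c\a_0$ almost everywhere in
$\Gamma_{\delta_0}^k$; this is trivial where $\a_0=0$. In this cone we thus have
$$\frac c{|r|}\le\a_k=D+\lambda\a_0\le CD.$$
Now Lemmas \ref{positive} and \ref{bounds} show that $I(s)\ge c$ for {\it all} unit
vectors $s\in Q$. Using \eqref{loop} again, we get $D\ge c\a_0$ almost everywhere
in $Q$. This means that $\a_k\ge(\lambda+c)\a_0$, contrary to the choice of
$\lambda$. The claim is proved.

We have found positive numbers $\lambda_1,\dots,\lambda_m$ with
$\a_k=\lambda_k\a_0$ almost everywhere. Put
$q(r)=r_0^2+\sum_k\lambda_kr_k^2$. Then $\nabla\nu=\a_0\nabla q/2$, and Euler's
identity gives $\nu=\a_0q$. Hence $\nabla\log\nu=\nabla\log\sqrt q$ almost
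everywhere in $Q$. So $\nu^2$ is a multiple of $q$, and $K$ is an ellipsoid.
\end{proof}

\section{The solution for complex bodies in $\C^2$}

Let $\F=\C$ or $\F=\Hq$, and identify $\F$ with $\R^d$, where $d=2$ or $d=4$. In
this section $K$ is the unit ball of a norm on $\F^2$, so that
$\|y\mu\|=\|y\|\,|\mu|$ for $\mu\in\F$.

Every real linear functional on $\F^2$ has the form
$y\mapsto\re(b_1y_1+b_2y_2)$. The value of $h_K$ at this functional is
$$h(b_1,b_2)=\max_{y\in K}|b_1y_1+b_2y_2|.$$
For $v,w\in\R^d$ put $P(w)=\|(w,1)\|$ and $H(v)=h(1,-v)$. These functions are
Lipschitz, and comparable to $1+|w|$ and $1+|v|$ respectively. Also
$H(v)/|v|\to H_\infty:=h(0,1)$ as $|v|\to\infty$. Duality of the norms gives
\begin{equation}\label{polar}
P(w)=\sup_{v\in\R^d}\frac{|w-v|}{H(v)}.
\end{equation}

\begin{lemma}\label{riesz}
If $K$ satisfies \eqref{eq}, then $H\in C^1(\R^d)$ and, for some $\kappa>0$,
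\begin{equation}\label{integral}
\frac1{H(v)}=\kappa\int_{\R^d}\frac{P(w)^{1-2d}}{|w-v|}\,dw,\qquad v\in\R^d.
\end{equation}
\end{lemma}

\begin{proof}
Let $\xi$ be the functional $\re(y_1-vy_2)$. Then $a(\xi)$ is the limit, as
$\e\to0$, of $(2\e)^{-1}$ times the integral of $e^{-\|y\|}$ over the set
$|\re(y_1-vy_2)|\le\e$. Replace $y$ by $y\mu$ and average over $|\mu|=1$. Since
$d\ge2$, for $q\ne0$ the quantity
$(2\e)^{-1}{\mathbb P}(|\re(q\mu)|\le\e)$ is at most $C/|q|$, and it tends to
$c/|q|$. By dominated convergence,
$$a(\xi)=c\int_{\F^2}\frac{e^{-\|y\|}}{|y_1-vy_2|}\,dy.$$
Substitute $y=(w\mu,\mu)$ with $w,\mu\in\F$, so that $dy=|\mu|^d\,dw\,d\mu$, and
integrate in $\mu$. Together with \eqref{eq}, this gives \eqref{integral}.

The kernel $1/|w|$ is locally integrable, and
$|\nabla P^{1-2d}|\le C(1+|w|)^{-2d}$. So the integral is a $C^1$ function of $v$.
\end{proof}

Let $B$ be the open ball in $\R^d$ with center $z$ and radius $\rho$. Let
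$\tilde w=z+\rho^2(w-z)/|w-z|^2$ be the inversion in its boundary. For $f=P$ and
$f=H$ define
$$f^\sharp(w)=\frac{|w-z|}{\rho}\,f(\tilde w).$$
These functions extend continuously to $w=z$, and are positive there. In
particular, $H^\sharp(z)=\rho H_\infty$.

\begin{lemma}\label{order}
Suppose that $K$ satisfies \eqref{eq} and that $H\ge H^\sharp$ in $B$. Then either
$H=H^\sharp$ in $B$, or there is $c>0$ such that
$$H(v)-H^\sharp(v)\ge c\,(\rho-|v-z|),\qquad v\in B.$$
\end{lemma}

\begin{proof}
For $v,w\in B$ put $\ell=|w-v|$ and $\ell^\sharp=\rho^{-1}|w-z|\,|\tilde w-v|$. A
direct computation gives
\begin{equation}\label{ell}
(\ell^\sharp)^2-\ell^2=\rho^{-2}\big(\rho^2-|w-z|^2\big)\big(\rho^2-|v-z|^2\big)>0.
\end{equation}
In particular, $\ell^\sharp$ is symmetric in $v$ and $w$, and
$\ell<\ell^\sharp\le2\rho$. We also have
$\rho^{-2}|w-z|\,|v-z|\,|\tilde w-\tilde v|=\ell$.

Split the supremum in \eqref{polar} between $B$ and its complement, and invert the
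complement. For $w\in B$ we obtain
$$P(w)=\sup_{v\in B}\max\Big\{\frac{\ell}{H(v)},\frac{\ell^\sharp}{H^\sharp(v)}\Big\},
\qquad
P^\sharp(w)=\sup_{v\in B}\max\Big\{\frac{\ell^\sharp}{H(v)},\frac{\ell}{H^\sharp(v)}\Big\}.$$
Of these four fractions, $\ell^\sharp/H^\sharp(v)$ is the largest. Hence
$P\ge P^\sharp$ in $B$.

Split the integral in \eqref{integral} in the same way. The inversion has Jacobian
$(\rho/|w-z|)^{2d}$, so for $v\in B$
$$\frac1{H(v)}=\kappa\int_B\Big(\frac{P^{1-2d}}{\ell}
+\frac{(P^\sharp)^{1-2d}}{\ell^\sharp}\Big)dw,\quad
\frac1{H^\sharp(v)}=\kappa\int_B\Big(\frac{P^{1-2d}}{\ell^\sharp}
+\frac{(P^\sharp)^{1-2d}}{\ell}\Big)dw.$$
Subtracting, we get
$$\frac1{H^\sharp(v)}-\frac1{H(v)}=\kappa\int_B
\Big(\frac1\ell-\frac1{\ell^\sharp}\Big)\big((P^\sharp)^{1-2d}-P^{1-2d}\big)\,dw.$$
If $P=P^\sharp$ in $B$, then $H=H^\sharp$ in $B$. Otherwise, use the bound
$1/\ell-1/\ell^\sharp\ge((\ell^\sharp)^2-\ell^2)/(16\rho^3)$ together with
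\eqref{ell}. It shows that the right-hand side is at least $c(\rho-|v-z|)$. It
remains to note that $H$ and $H^\sharp$ are bounded below in $B$.
\end{proof}

\begin{theorem}\label{thm-complex}
Let $K$ be the unit ball of a complex norm on $\C^2$, or of a quaternionic norm on
$\Hq^2$. If $K$ satisfies \eqref{bp5}, then $K$ is an ellipsoid.
\end{theorem}

\begin{proof}
Fix $z\in\R^d$. For $\rho>0$, $0\le t<1$ and $\theta\in S^{d-1}$ put
$$\Theta(\rho,t,\theta)=\frac{H(z+\rho t\theta)-h(t,-tz-\rho\theta)}{1-t}.$$
The numerator is the value of $H-H^\sharp$ at $z+\rho t\theta$, since
$h(t,-tz-\rho\theta)=tH(z+\rho\theta/t)$ for $t>0$. It vanishes at $t=1$, and it is
of class $C^1$ for $t>0$. So $\Theta$ extends continuously to $t=1$.

Let $L$ be the Lipschitz constant of $H$. Then
$$tH(z+\rho\theta/t)\le tH(z+\rho t\theta)+L\rho(1-t^2),$$
and hence $\Theta\ge\inf H-2L\rho>0$ for small $\rho$. On the other hand,
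$\Theta(\rho,0,\theta)=H(z)-\rho H_\infty$ is negative for large $\rho$.

So there is a smallest $\rho$ at which the minimum of $\Theta(\rho,\cdot,\cdot)$
over $[0,1]\times S^{d-1}$ equals zero. For this $\rho$ we have $H\ge H^\sharp$ in
$B$, and the second alternative of Lemma \ref{order} is impossible. Therefore
$H=H^\sharp$ in $B$, and by inversion in all of $\R^d$. Evaluating at $z$ gives
$\rho=H(z)/H_\infty$.

We finish as in \cite{LZ}. Expand the equality $H(R\theta)=H^\sharp(R\theta)$ as
$R\to\infty$:
$$H(R\theta)=H_\infty R+H_\infty\Big(\frac{H(z)\nabla H(z)}{H_\infty^2}-z,\ \theta\Big)+o(1).$$
The left-hand side does not depend on $z$. Hence the vector
$H(z)\nabla H(z)/H_\infty^2-z$ is constant; call it $-v_0$. Integrating, we get
$H(v)^2=H_\infty^2|v-v_0|^2+\beta$ for some $\beta>0$. Consequently
$$h(b_1,b_2)^2=|b_1|^2H(-b_1^{-1}b_2)^2=H_\infty^2|b_2+b_1v_0|^2+\beta|b_1|^2.$$
Thus $h_K^2$ is a quadratic form, and $K$ is an ellipsoid.
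\end{proof}

\section{Bodies without symmetries}\label{nosym}

Write $N(x)=\|x\|$, and assume that $N$ is of class $C^2$ outside the origin. The
function
$$M(x)=\int_{\R^n}|(\nabla N(y),x)|\,e^{-N(y)}\,dy$$
is a multiple of the support function of the projection body of $K$. Suppose that
$K$ satisfies \eqref{eq}. Then $a(\nabla N(x))=c_0$ for every $x\ne0$, because
$h_K(\nabla N(x))=1$. So \eqref{half} gives
\begin{equation}\label{gap}
\begin{split}
G(x)&:=M(x)-2c_0N(x)\\
&=\int_{\R^n}\Big(|(\nabla N(y),x)|-\sgn(\nabla N(x),y)\,(\nabla N(y),x)\Big)
e^{-N(y)}\,dy\ge0.
\end{split}
\end{equation}
This inequality expresses the classical fact that a section of $K$ is contained in
each projection of $K$ onto the same hyperplane. The new point is the following
identity.

\begin{lemma}\label{orthogonality}
If $K$ satisfies \eqref{eq}, then
$$\int_{S^{n-1}}G\,\big(n|\nabla N|^2-N\Delta N\big)N^{-n-1}\,dx=0.$$
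\end{lemma}

\begin{proof}
For almost all $x$,
$$\nabla M(x)=\int_{\R^n}\sgn(\nabla N(y),x)\,\nabla N(y)\,e^{-N(y)}\,dy.$$
Take the scalar product with $\nabla N(x)e^{-N(x)}$, and integrate first in $x$,
using \eqref{half} with $\xi=\nabla N(y)$. We get
$$\int_{\R^n}(\nabla M,\nabla N)\,e^{-N}=2c_0\int_{\R^n}|\nabla N|^2e^{-N}.$$
The function $G$ is Lipschitz and homogeneous of degree $1$, so we may integrate by
parts:
$$0=\int_{\R^n}(\nabla G,\nabla N)\,e^{-N}
=\int_{\R^n}G\,\big(|\nabla N|^2-\Delta N\big)e^{-N}.$$
In polar coordinates, the last integral is $(n-1)!$ times the integral in the
statement.
\end{proof}

\begin{theorem}\label{thm-curv}
Let $n\ge3$, and let $K$ be an origin symmetric convex body in $\R^n$ whose norm
$N$ is of class $C^2$ outside the origin. Suppose that
\begin{equation}\label{pinch}
N\Delta N<n|\nabla N|^2\qquad\text{on }S^{n-1},
\end{equation}
or equivalently that $\Delta N^{1-n}>0$ outside the origin. If $K$ satisfies
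\eqref{bp5}, then $K$ is an ellipsoid.
\end{theorem}

\begin{proof}
By Lemma \ref{orthogonality} and \eqref{gap}, $G=0$. Hence
$(\nabla N(x),y)(\nabla N(y),x)\ge0$ for all non-zero $x,y$.

Suppose that $(\nabla N(x),y)=0$ but $(\nabla N(y),x)\ne0$. Replace $y$ by
$y\pm\e x$ with small $\e>0$. The first factor becomes $\pm\e N(x)$, while the
second keeps its sign. This is a contradiction. So Proposition \ref{blaschke}
applies.
\end{proof}

\bigbreak

{\bf Remark 1.} The dimension conditions in Theorem \ref{thm-block} have two
sources. The condition $p_k\ge2$ makes the density of $\tilde\omega_k$ strictly
concave near zero, and this yields the lower bounds in Lemmas \ref{positive} and
\ref{bounds}. It is what separates $n\ge3$ from the plane, where Radon curves
exist. The condition $p_j\ge3$ for the remaining blocks makes the density of
$\omega_j$ log-concave. Without it, positivity can fail. For unconditional bodies
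in $\R^3$, a generic point $y\in\xi_s^\perp$ is determined by $r(y)$ up to sign,
and the measure representing $J_s^k$ takes both signs.

\medbreak

{\bf Remark 2.} For the Euclidean ball, the two sides of \eqref{pinch} are $n-1$
and $n$. So \eqref{pinch} is an upper bound for the curvature, and it is a real
restriction. By \eqref{linear}, equation \eqref{bp5} is preserved by linear maps,
so it suffices to have \eqref{pinch} for one linear image of $K$. We do not know
how to remove this condition.

\end{document}
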